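\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diag}{diag}
\newtheorem{theo}{Theorem}[section]
\newtheorem{defin}{Definition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rmk}{Remark}[section]

\begin{document}
\title{\Large Can a planar crystal avoid Van Hove singularities?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Van Hove (\cite{VH}, 1953) deduced from Morse theory that the density of states of a generic two dimensional crystal has logarithmic peaks. His argument does not decide whether band crossings can remove them. We prove that they cannot if the couplings have finite range or decay exponentially: the density of states always has a singularity that is at least logarithmic. No assumption is made on crossings or critical points. The decay condition is sharp on the stretched exponential scale. For every $\theta<1$ we construct a four band operator with couplings $O(e^{-|n|^\theta})$ whose density of states is bounded. Single bands of low regularity, lattice vibrations and Schr\"odinger operators are also discussed.
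\end{abstract}

\noindent{\bf Keywords:} periodic operators, density of states, Van Hove singularities, band crossings, Gevrey symbols.

\smallskip
\noindent{\bf MSC2020:} 47A10, 81Q10, 35J10, 58E05.

\section{Introduction}

A basic feature of two dimensional crystals is that their density of states blows up at certain energies. These peaks strengthen the effect of interactions, and much work on superconductivity and magnetism in layered materials aims at moving the Fermi level onto one of them \cite{CB}. It is commonly said that the topology of the Brillouin zone makes them unavoidable. In this paper we determine when this is true.

We first recall the model; see \cite{Ku} for a survey. A periodic lattice operator acts on $\ell^2(\Z^2;\C^N)$ by
$$
(\mathcal H\psi)(m)=\sum_{n\in\Z^2}h(n)\psi(m+n),\qquad h(-n)=h(n)^*,
$$
where the $N\times N$ matrices $h(n)$ are the couplings. Its symbol $H(k)=\sum_n h(n)e^{in\cdot k}$ is a Hermitian matrix function on $\T^2=\R^2/(2\pi\Z)^2$. The eigenvalues $\lambda_1(k)\le\dots\le\lambda_N(k)$ of $H(k)$ are the \emph{bands}. The \emph{density of states measure} is
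\begin{equation}\label{eq:dos}
\mu(I)=\frac1{4\pi^2}\sum_{j=1}^N\big|\{k\in\T^2:\ \lambda_j(k)\in I\}\big|.
\end{equation}
We say that the density of states is bounded if $\mu(I)\le C|I|$ for all intervals $I$.

Montroll \cite{Mo} found logarithmic peaks for a square lattice by explicit computation. Van Hove \cite{VH} explained them: a Morse function on $\T^2$ has saddle points, and a non-degenerate saddle at energy $E_*$ contributes a multiple of $\log(1/|E-E_*|)$ to the density. He stated his conclusion for crystals in general position. The difficulty beyond that case is that bands are only Lipschitz continuous where they cross, and a saddle located on a crossing may produce no divergence. Three examples illustrate the situation.

\begin{itemize}
\item[(I)] \emph{The square lattice.} The band $f(k)=\cos k_1+\cos k_2$ has two saddles. Its density has a logarithmic peak at $E=0$ and is bounded away from that energy.

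\item[(II)] \emph{A band without a peak.} Let $H$ be diagonal, with the nine entries $f(k+\frac{2\pi}3l)$, $l\in\{0,1,2\}^2$. Then $\lambda_1\le-1$ everywhere, so by (I) the contribution of $\lambda_1$ to $\mu$ has bounded density. Thus no argument that treats one band at a time can succeed.

\item[(III)] \emph{A saddle hidden in a contact.} The matrix
$$
\begin{pmatrix}3x^2&y\\ y&x^2\end{pmatrix}
$$
has eigenvalues $2x^2\pm\sqrt{y^2+x^4}$. The lower one has a topological saddle at the origin. Nevertheless, the scaling argument of Lemma \ref{lem:contact} below shows that a neighborhood of the origin contributes a bounded density.
\end{itemize}

Since \cite{VH}, the theory has been extended in several directions. Phillips \cite{Ph} incorporated degeneracies caused by symmetry into the Morse relations. Degenerate critical points of a smooth band and the resulting divergences are classified in \cite{CSBC,YF}. Berkolaiko and Zelenko \cite{BZ} developed a rigorous Morse theory for ordered eigenvalues of generic self-adjoint families. For arbitrary analytic families, G\'erard and Nier \cite{GN} showed that the threshold energies form a discrete set. None of these results prevents \emph{all} saddles of \emph{all} bands from being hidden as in (III). To our knowledge, it has remained open whether a planar periodic lattice operator, even one of finite range, can have a bounded density of states.

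We show that \emph{this is impossible for exponentially decaying couplings, and possible for every stretched exponential decay rate}. The first statement holds in the following setting.

\begin{defin}
Functions $\lambda_1\le\dots\le\lambda_N$ on $\T^2$ form an analytic band system if, near each point of $\T^2$, they are the eigenvalues of a real analytic family of $N\times N$ Hermitian matrices. We define $\mu$ by \eqref{eq:dos}, and put $E_-=\min\lambda_1$ and $E_+=\max\lambda_N$.
\end{defin}

If $\|h(n)\|\le Ce^{-c|n|}$, then the bands of $\mathcal H$ form such a system. So do the bands lying in any one connected component of its spectrum (see Lemma \ref{lem:reduce}). Our main results are as follows.

\begin{theo}\label{theo:main}
For every analytic band system there are $E_*\in\R$ and $c>0$ such that at least one of the following holds for all small $\eps>0$.
\begin{itemize}
\item[\upshape(1)] $\mu(\{E_*\})>0$, that is, there is a flat band.
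\item[\upshape(2)] $E_*\in\{E_-,E_+\}$ is attained along an arc in $\T^2$, and
$$\mu([E_*-\eps,E_*+\eps])\ge c\sqrt\eps.$$
\item[\upshape(3)] $E_-<E_*<E_+$ and
\begin{equation}\label{eq:log}
\mu([E_*-\eps,E_*+\eps])\ge c\,\eps\log\frac1\eps .
\end{equation}
\end{itemize}
In particular, the density of states is never bounded. If $\mu$ has no atoms, then on a one-sided neighborhood of $E_*$ it has a density that is at least $c\log(1/|E-E_*|)$.
\end{theo}

\begin{theo}\label{theo:example}
For every $\theta\in(0,1)$ there is a periodic lattice operator with $N=4$ and $\|h(n)\|\le Ce^{-|n|^\theta}$ whose density of states is bounded.
\end{theo}

\begin{rmk}
By separating real and imaginary parts, one obtains an example with real couplings and $N=8$. Crossings are essential in Theorem \ref{theo:example}: a single band with Lipschitz gradient always satisfies \eqref{eq:log}. See Theorem \ref{theo:single}.
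\end{rmk}

\begin{rmk}
Discard the couplings with $|n|>R$ in Theorem \ref{theo:example}. The bands move by at most $Ce^{-R^\theta/2}$, so the resulting finite range operators satisfy $\mu(I)\le C(|I|+e^{-R^\theta/2})$ uniformly in $R$. Hence \eqref{eq:log} is not uniform on $C^\infty$-bounded sets of symbols. This is why Theorem \ref{theo:main} does not follow from the generic case by a simple approximation.
\end{rmk}

$\bullet$ {\bf Sketch of the proofs.} Theorem \ref{theo:main} is proved in two steps.

\medskip
{\bf Step 1:} \emph{Count the level curves of all bands together.} Suppose that $q$ bands take the value $E$ at a point $p$, and that altogether $b$ half-branches of their $E$-level curves leave $p$. The Euler characteristic of the torus gives $\sum(2q-b)=0$. The bottom of the spectrum contributes a positive term, so $b>2q$ somewhere.

\medskip
{\bf Step 2:} \emph{Show that too many branches force a slow band.} In (III) we have $b=2q=4$. If $b>2q$, then a segment at distance $x$ from $p$ meets more than $q$ branches, counted with multiplicity. The corresponding eigenvectors are linearly dependent. From the dependence we build a quasi-mode, which shows that one band moves with slope $O(x)$ along the segment. Integrating $\eps/x$ in $x$ gives the logarithm.

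\medskip
The sum in Step 1 is finite because of analyticity, and Theorem \ref{theo:example} exploits this. With the help of three other bands, a saddle can be hidden at the price of creating a new one on half the energy scale. We repeat this move infinitely often in a bounded region, so that the last saddle never appears.

\medskip
\noindent{\bf More notations:} $|\cdot|$ denotes length, area or the Euclidean norm. A \emph{family} is a Hermitian matrix function of $k\in\R^2$. Constants $c,C>0$ may change from line to line.

\medskip
\noindent{\bf Outline of the paper.} Section 2 describes the level curves of an analytic band system. Theorems \ref{theo:main} and \ref{theo:example} are proved in Sections 3 and 4. Section 5 treats single bands, lattice vibrations and Schr\"odinger operators.

\section{Structure of the level curves}

We begin with a standard reduction, which is used for both theorems.

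\begin{lem}\label{lem:reduce}
Let $H$ be a smooth (or analytic) family, and let $E$ be an eigenvalue of $H(p)$ of multiplicity $q$. Near $p$, the eigenvalues of $H(k)$ close to $E$ are those of $E+A(k)$, where $A$ is a smooth (or analytic) $q\times q$ family with $A(p)=0$.
\end{lem}

\begin{proof}
Let $\Pi(k)$ be the Riesz projection of $H(k)$ for a small circle around $E$. Let $W_0$ be an isometry from $\C^q$ onto the range of $\Pi(p)$. Put
\begin{equation}\label{eq:reduce}
W=\Pi W_0(W_0^*\Pi W_0)^{-1/2},\qquad A=W^*(H-E)W .
\end{equation}
Then $W(k)$ is an isometry onto the range of $\Pi(k)$, and the claim follows.
\end{proof}

The same formula applies to any finite group of eigenvalues separated from the rest of the spectrum.

For the rest of this section, we fix an analytic band system and \emph{assume that $\mu$ has no atoms}. Then no band is constant on an open set, and $\det A\not\equiv0$ in Lemma \ref{lem:reduce}. The bands are continuous subanalytic functions. We use the following triangulation theorem (\cite{Sh}; see also \cite[Chapter 4]{Co}): \emph{for a continuous subanalytic function on a compact subanalytic set, there is a homeomorphism from a finite simplicial complex onto the set under which the function becomes affine on each simplex.}

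In particular, near $p$ the level set $\{\lambda_j=\lambda_j(p)\}$ consists of $p$ and finitely many disjoint arcs leaving $p$. Let $b_j(p)\ge0$ be their number. It depends only on the topology of the level set near $p$. The next lemma is a form of the sector count in \cite{Ph} and of the polyhedral index theorem in \cite{Ba}. We include the proof because whole curves of critical points must be allowed.

\begin{lem}\label{lem:euler}
For each $j$, we have $b_j(p)=2$ for all but finitely many $p$, and
$$\sum_{p\in\T^2}(2-b_j(p))=0.$$
\end{lem}

\begin{proof}
Triangulate $\T^2$ so that $\lambda_j$ is affine on each triangle. It is constant on none of them. Call an edge horizontal if $\lambda_j$ is constant on it. Every edge belongs to two triangles, so $b_j(p)=2$ unless $p$ is a vertex.

At a vertex $p$, the number $b_j(p)$ is the number of horizontal edges at $p$, plus the number of triangles at $p$ in which $\lambda_j(p)$ lies strictly between the other two vertex values. Each triangle has either exactly one such middle vertex or exactly one horizontal edge, but not both. A horizontal edge has two endpoints and belongs to two triangles. Hence the sum of $b_j$ over the vertices equals the number $F$ of triangles. If there are $V$ vertices, then $0=\chi(\T^2)=V-\frac32F+F$. So $2V-F=0$.
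\end{proof}

Now define
$$
q(p,E)=\#\{j:\ \lambda_j(p)=E\},\qquad b(p,E)=\sum_{j:\,\lambda_j(p)=E}b_j(p).
$$
Summing Lemma \ref{lem:euler} over $j$, we obtain
\begin{equation}\label{eq:count}
\sum_{(p,E)}\big(2q(p,E)-b(p,E)\big)=0,
\end{equation}
where only finitely many terms are nonzero. We also need a metric description of the branches.

\begin{lem}\label{lem:branches}
Let $q(p,E)\ge1$, and let $A$ be as in Lemma \ref{lem:reduce}. There are orthonormal coordinates $(x,y)$ centered at $p$, and constants $C_0,L\ge1$ and $x_0\in(0,1)$, with the following properties.
\begin{itemize}
\item[\upshape(1)] Near $p$, the set $\{\det A=0\}\setminus\{p\}$ is a finite union of graphs $y=y_i(x)$, each over $0<x<x_0$ or over $-x_0<x<0$, and $|y_i(x)|\le C_0|x|$.
\item[\upshape(2)] Two different graphs on the same side satisfy $|y_i(x)-y_l(x)|\ge|x|^L$.
\item[\upshape(3)] On the $i$-th graph, $\dim\ker A$ is a constant $\nu_i$, and $\sum_i\nu_i=b(p,E)$.
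\end{itemize}
\end{lem}

\begin{proof}
Choose coordinates so that the lowest order homogeneous part of $\det A$ does not vanish on the $y$-axis away from $0$. By the Weierstrass preparation theorem and Puiseux's theorem, on each side of $x=0$ the small roots of $\det A(x,\cdot)$ are convergent series in a fractional power of $|x|$. By the choice of coordinates they are $O(|x|)$. The real roots are the series with real coefficients. This gives (1).

The difference of two distinct series has a nonzero leading term, which gives (2) after decreasing $x_0$.

For each $i$ and $j$, the set of $x$ with $\lambda_j(x,y_i(x))=E$ is subanalytic, so it is a finite union of points and intervals. After decreasing $x_0$ again, each graph is either contained in $\{\lambda_j=E\}$ or disjoint from it. Counting the pairs $(i,j)$ of the first kind in two ways gives (3).
\end{proof}

\section{Proof of Theorem \ref{theo:main}}

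Consider a $q\times q$ matrix that depends affinely on one parameter and is not always singular. The dimensions of its kernels add up to at most $q$. The main estimate is a quantitative version of this fact.

\begin{lem}\label{lem:key}
Let $J$ be an interval of length $r$, and let $A:J\to\C^{q\times q}$ be Hermitian and $C^2$, with $\|A''\|\le K$. Let $y_1,\dots,y_m\in J$ have mutual distances at least $d>0$, and assume that
$$\sum_{l=1}^m\dim\ker A(y_l)>q.$$
Then there is an index $i$ such that
$$
\operatorname{dist}\big(0,\operatorname{spec}A(y)\big)\le 2mKr\,|y-y_i|\qquad\text{for all $y\in J$ with }|y-y_i|\le\frac d{4m}.
$$
\end{lem}

\begin{proof}
The sum of the kernels cannot be direct. So there are $u_l\in\ker A(y_l)$, not all zero, with $\sum_lu_l=0$. Normalize them so that $\max_l|u_l|=|u_i|=1$. For $y\in J$ with $0<|y-y_i|\le d/(4m)$, put
$$
w=\sum_{l=1}^m\frac{u_l}{y-y_l}.
$$
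Since $A(y_l)u_l=0$ and $\sum_lA'(y)u_l=0$, we have
$$
A(y)w=\sum_{l=1}^m\left(\frac{A(y)-A(y_l)}{y-y_l}-A'(y)\right)u_l .
$$
Thus $|A(y)w|\le mKr$. On the other hand, $|y-y_l|\ge d/2$ for $l\ne i$, so
$$
|w|\ge\frac1{|y-y_i|}-\frac{2m}d\ge\frac1{2|y-y_i|}.
$$
As $A(y)$ is Hermitian, it has an eigenvalue of modulus at most $|A(y)w|/|w|$.
\end{proof}

\begin{cor}\label{cor:log}
If $\mu$ has no atoms and $b(p,E_*)>2q(p,E_*)$, then \eqref{eq:log} holds.
\end{cor}

\begin{proof}
Use Lemma \ref{lem:branches} at $(p,E_*)$. On one side, say $x>0$, the graphs $y_1,\dots,y_m$ satisfy $\sum\nu_i>q$. Let $K\ge1$ bound $\|\partial_y^2A\|$ near $p$. For fixed $x\in(0,x_0)$, apply Lemma \ref{lem:key} to $A(x,\cdot)$ with
$$J=[-2C_0x,2C_0x],\qquad r=4C_0x,\qquad d=x^L.$$
Put $\ell=\eps/(8mKC_0x)$. If $x\ge\eps^{1/(L+1)}$, then $\ell\le d/(4m)\le C_0x$. Hence, for some $i$, the matrix $A(x,y)$ has an eigenvalue in $[-\eps,\eps]$ whenever $|y-y_i(x)|\le\ell$. By Fubini's theorem,
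$$
4\pi^2\mu([E_*-\eps,E_*+\eps])\ge\int_{\eps^{1/(L+1)}}^{x_0}\frac{\eps\,dx}{4mKC_0x}\ge c\,\eps\log\frac1\eps
$$
for all small $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
If $\mu$ has an atom, then (1) holds. Assume that it has none.

\smallskip
\emph{Case 1: $b(p,E_-)>0$ or $b(p,E_+)>0$ for some $p$.} By symmetry, consider $E_-$. The reduced matrix $A$ at $(p,E_-)$ is nonnegative, and it has a kernel along a graph $y=y_1(x)$. Let $u\in\ker A(x,y_1(x))$ be a unit vector. The function $y\mapsto\langle u,A(x,y)u\rangle$ is nonnegative and vanishes at $y_1(x)$, so it is at most $C|y-y_1(x)|^2$. Thus $\lambda_1\le E_-+\eps$ on a strip of width $c\sqrt\eps$ around the graph, and (2) holds.

\smallskip
\emph{Case 2: $b(p,E_\pm)=0$ for all $p$.} The terms of \eqref{eq:count} with $E=E_\pm$ are nonnegative, and those at which $E_\pm$ is attained are positive. So there is a negative term, with $E_-<E_*<E_+$. Corollary \ref{cor:log} gives (3).

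\smallskip
It remains to prove the pointwise bound. In both cases \eqref{eq:log} holds. Let
$$F_\pm(\eps)=\mu(\{E:\ 0\le\pm(E-E_*)\le\eps\}).$$
By \cite{CLR}, the area of the members of a bounded subanalytic family of planar sets is a polynomial in finitely many positive globally subanalytic functions of the parameter and their logarithms. In one variable, these functions have convergent Puiseux expansions at $0^+$. So, for small $\eps$, each $F_\pm$ is a polynomial in $\log\eps$ whose coefficients are convergent Puiseux series.

Such an expansion can be differentiated term by term. Since $F_\pm(0^+)=0$, either $F_\pm$ vanishes near $0$, or
$$F_\pm\sim c\,\eps^\gamma\log^l(1/\eps),\qquad F_\pm'\sim\gamma F_\pm/\eps$$
for some $\gamma>0$ and $l\ge0$. By \eqref{eq:log}, one of the two functions is at least $c\,\eps\log(1/\eps)$. Its derivative is then at least $c\log(1/\eps)$.
\end{proof}

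\section{Proof of Theorem \ref{theo:example}}

Fix $s\in(1,1/\theta)$. A function is called \emph{Gevrey} if its derivatives of order $n$ are locally bounded by $C^{n+1}(n!)^s$. This class contains cut-off functions and is closed under products and compositions. The Fourier coefficients of a Gevrey function on $\T^2$ are $O(e^{-c|n|^{1/s}})$. So it suffices to construct a Gevrey $4\times4$ family on $\T^2$ with bounded density of states.

\subsection{Two criteria for bounded density}

A family $H$ with eigenvalues $\lambda_j$ is \emph{tame} on a set $\mathcal Z\subset\R^2\times\R$, with constant $C$, if
$$
\sum_j\big|\{k:\ (k,\lambda_j(k))\in\mathcal Z,\ \lambda_j(k)\in I\}\big|\le C|I|\qquad\text{for all intervals }I.
$$
It is tame on $\Omega\subset\R^2$ if it is tame on $\Omega\times\R$. Tameness is preserved under finite unions of sets and direct sums of families.

A point $(p,E)$ is \emph{regular} for $H$ if some directional derivative $\partial_eH(p)$ is positive definite on $\ker(H(p)-E)$. The condition is void when the kernel is trivial. This is the regularity condition of \cite{BZ}. When the eigenvalues through $(p,E)$ are smooth with smooth eigenvectors, it says that they all increase to first order in a common direction.

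\begin{lem}\label{lem:regular}
Let $\mathcal Z$ be a compact set of regular points of a $C^1$ family $H_0$. Then all families that are sufficiently $C^1$-close to $H_0$ are tame on $\mathcal Z$, with a common constant.
\end{lem}

\begin{proof}
By compactness, it suffices to work near one point $(p,E)\in\mathcal Z$. Let $k$ be close to $p$ and $H$ close to $H_0$. Every unit eigenvector $u$ of $H(k)$ whose eigenvalue lies in a small open interval $J\ni E$ is close to $\ker(H_0(p)-E)$. Hence $\langle u,\partial_eH(k)u\rangle\ge c>0$.

On a segment parallel to $e$, the function $\lambda_j$ is Lipschitz. By first order perturbation theory, its derivative, where it exists, equals $\langle u,\partial_eHu\rangle$ for some unit eigenvector $u$ belonging to $\lambda_j$. So $\lambda_j$ crosses $J$ at most once, with slope at least $c$. The preimage of an interval $I\subset J$ on the segment therefore has length at most $|I|/c$. Fubini's theorem completes the proof.
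\end{proof}

\begin{defin}
A point $(p,E)$ is a simple contact of a smooth family $H_0$ if, near $p$, the eigenvalues through $(p,E)$ can be labeled as smooth functions $g_1,\dots,g_q$ with smooth orthonormal eigenvectors, and one of the following holds.
\begin{itemize}
\item[\upshape(a)] $q=3$, and the vectors $\nabla g_i(p)$ are pairwise linearly independent.
\item[\upshape(b)] $q=2$, the vectors $\nabla g_i(p)$ are nonzero and have opposite directions, and the restriction of $g_1$ to the curve $\{g_1=g_2\}$ has a non-degenerate critical point at $p$.
\end{itemize}
\end{defin}

\begin{lem}\label{lem:contact}
A simple contact $(p,E)$ of $H_0$ has a neighborhood $\mathcal Z$ with the following property. Every smooth family $H$ that is sufficiently $C^3$-close to $H_0$ and has the same $2$-jet at $p$ is tame on $\mathcal Z$.
\end{lem}

\begin{proof}
Reduce $H$ and $H_0$ by \eqref{eq:reduce}, with the same $W_0$. Conjugate both reductions by a smooth unitary family that diagonalizes the second one. On a fixed neighborhood of $p$, the reduction of $H$ becomes
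$$A=\diag(g_i-E)+R,$$
where $R$ is uniformly bounded in $C^3$ and has zero $2$-jet at $p$. Take affine coordinates $(t,y)$ centered at $p$.

In case (a), let $\Delta_r(t,y)=(rt,ry)$, and let $A_*$ be the diagonal matrix of the linear parts of the $g_i$. Every point $(k,E')$ with $k\ne0$ is regular for $A_*$. Indeed, two independent linear forms have a common direction of increase. If all three agree at $k$, their common value is nonzero, and one of the directions $\pm k$ works.

In case (b), choose $y$ proportional to the linear part of $g_1$, and let $\Delta_r(t,y)=(\sqrt r\,t,ry)$. Keeping only the terms $y$ and $t^2$ of the Taylor expansions, define
$$A_*=\diag(v_1y+w_1t^2,\ -v_2y+w_2t^2),\qquad v_1,v_2>0.$$
The non-degeneracy in (b) means that $v_1w_2+v_2w_1\neq0$. The two entries can agree at $k\ne0$ only if $t\neq0$, and then their gradients are independent. So again all points with $k\ne0$ are regular.

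In both cases, $r^{-1}A\circ\Delta_r\to A_*$ in $C^1_{\rm loc}$ as $r\to0$, uniformly in $H$. Let $Q=[-1,1]^2$, and let $\Sigma$ be the closure of $Q\setminus\Delta_{1/2}Q$. By Lemma \ref{lem:regular}, the rescaled families are tame on $\Sigma$ with a common constant $C$ for $r\le r_0$. Hence $A$ is tame on $\Delta_r\Sigma$ with constant $Cr^{-1}\det\Delta_r\le C\sqrt r$. Summing over $r=2^{-n}r_0$ shows that $A$ is tame on $\Delta_{r_0}Q$.
\end{proof}

\subsection{A self-similar family}

We consider matrices of the form
$$
yB+P=\begin{pmatrix}X&yI_2\\ yI_2&Z\end{pmatrix},\qquad B=\begin{pmatrix}0&I_2\\ I_2&0\end{pmatrix},\qquad P=\begin{pmatrix}X&0\\0&Z\end{pmatrix},
$$
where $X$ and $Z$ are real symmetric $2\times2$ matrices. If $X=\diag(a_1,a_2)$ and $Z=\diag(z_1,z_2)$, we write $P=[a_1,z_1\,|\,a_2,z_2]$. In this case $yB+P$ splits into a \emph{first block} (coordinates $1,3$) and a \emph{second block} (coordinates $2,4$). Each block has the form
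\begin{equation}\label{eq:block}
\begin{pmatrix}a&y\\ y&z\end{pmatrix},\qquad\text{with eigenvalues}\qquad\frac{a+z}2\pm\sqrt{y^2+\frac{(a-z)^2}4}.
\end{equation}
Suppose that $a\ge z$. The upper eigenvalue is at least $a$ and the lower one is at most $z$. For $y\ne0$, their $y$-derivatives have the signs of $y$ and $-y$ respectively. If $a>z$ depend on a parameter $t$, then the $t$-derivative of the upper eigenvalue is $\omega a'+(1-\omega)z'$ for some $\omega\in[\frac12,1]$.

Put
$$
\xi(t)=20+4t,\qquad\alpha(t)=2+2t,\qquad\zeta(t)=2^{-t/4}.
$$
Choose a Gevrey function $\beta>\zeta$ on $[0,4]$ with the following properties.
\begin{itemize}
\item $\beta=\alpha$ near $0$, $\beta=\xi$ near $3$, and $\beta=t-3$ near $4$.
\item $\beta'>0$ on $[0,3]$. Moreover, $\beta\le\alpha$ on $[0,1]$, $\beta<\alpha$ on $[1,2]$, and $\beta\le\xi$ on $[2,3]$.
\item On $[3,4]$, $\beta$ has exactly two critical points: a non-degenerate maximum followed by a non-degenerate minimum.
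\end{itemize}
Then $\beta-\alpha$ has exactly one zero $t_*$ in $[3,4]$, and $\beta'(t_*)<0$. We also require that the function
\begin{equation}\label{eq:e}
e(t)=\alpha+\frac{(\beta-\alpha)^2}{2\beta-\alpha-\zeta}
\end{equation}
have only non-degenerate critical points in $[3,t_*]$.

This last condition can be arranged as follows. Direct differentiation gives $e'(3)>0$ and $e'(t_*)=2$. Let $\chi$ be a Gevrey cut-off supported in $(3,t_*)$ and equal to $1$ near the critical points of $e$. Replace $e$ by $e-\tau t\chi(t)$, where $\tau$ is a small regular value of $e'$. The right side of \eqref{eq:e} has positive $\beta$-derivative when $\beta>\alpha$. So this replacement corresponds to a small Gevrey change of $\beta$, which preserves the other properties.

Let $O(t)$ be a Gevrey path of rotations of $\R^2$, equal to the identity near $t=1$ and to the rotation by $\pi/2$ near $t=2$. Define $P_0(t)$ on $[0,4]$ by $Z=\diag(\zeta,\beta)$ and
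$$
X=\begin{cases}
\diag(\xi,\alpha),&0\le t\le1,\\
O\,\diag(\xi,\alpha)\,O^T,&1\le t\le2,\\
\diag(\alpha,\xi),&2\le t\le3,\\
\diag(\alpha,\beta),&3\le t\le4.
\end{cases}
$$
In words, the second block opens a gap, the two blocks exchange their upper edges, and the second block then closes its gap and moves down. The upper edge of the first block is increasing whenever the blocks are separate, yet it ends lower than it started.

The formulas near $t=4$ are exactly one half of those near $t=0$. So the rule $P_0(t+4)=\frac12P_0(t)$ extends $P_0$ to a Gevrey function on $\R$.

\begin{lem}\label{lem:loop}
Apart from finitely many simple contacts, all points $(t,y,E)$ with $0\le t\le4$ are regular for the family $M_0(t,y)=yB+P_0(t)$.
\end{lem}

\begin{proof}
\emph{Case 1: $1\le t\le2$.} Here $X\ge\alpha>\beta\ge Z$. At $y=0$, the eigenvalues $\zeta<\beta<\alpha<\xi$ are simple and have nonzero $t$-derivatives. Let $y\ne0$, and let $u=(u_1,u_2)\in\C^2\times\C^2$ be an eigenvector with eigenvalue $E$. The eigenvalue equations show that $u_1,u_2\neq0$ and
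$$
y\langle u,Bu\rangle=2\langle u_2,(E-Z)u_2\rangle=2\langle u_1,(E-X)u_1\rangle .
$$
This is positive if $E>\beta$ and negative if $E<\alpha$, and at least one of these inequalities holds. So $\partial_yM_0=B$ is definite on every eigenspace.

\smallskip
For the other values of $t$, the family splits into two blocks. Let $\Lambda_-<\Lambda_+$ be the eigenvalues of the first block. Since $\xi',\alpha'\ge2$ and $-1<\zeta'<0$, we have $\partial_t\Lambda_+>0$.

Since $\Lambda_-\le\zeta<\beta$, the eigenvalue $\Lambda_-$ can meet only the lower eigenvalue of the second block, and only for $y\neq0$. For $y\ne0$, both have $y$-derivatives with the sign of $-y$. For $y=0$, we have $\partial_t\Lambda_-=\zeta'\ne0$. So all points with $E=\Lambda_-$ are regular, and we disregard them.

\smallskip
\emph{Case 2: $t\in[0,1]\cup[2,3]$.} The $t$-derivative of the second block is positive definite, and $\partial_t\Lambda_+>0$. So the remaining points are regular.

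\smallskip
\emph{Case 3: $3\le t\le4$.} The remaining eigenvalues are $\Lambda_+$, $\beta+y$ and $\beta-y$. They are smooth, with smooth eigenvectors and nonzero gradients. Only their crossings need to be checked.

At $y=0$ and $t\ne t_*$, the crossing is double, with gradients $(\beta',\pm1)$. It is regular if $\beta'\neq0$, and it is a simple contact of type (b) at the two critical points of $\beta$. At $y=0$ and $t=t_*$, the crossing is triple, with gradients $(2,0)$ and $(\beta',\pm1)$. This is a simple contact of type (a).

Let $y\ne0$. A crossing $\Lambda_+=\beta+|y|$ is regular, because both $y$-derivatives have the same sign. A crossing $\Lambda_+=\beta-|y|$ occurs exactly when $t<t_*$, along two smooth curves $y=\pm y(t)$. Solving $(E-\alpha)(E-\zeta)=y^2=(\beta-E)^2$ shows that its energy is $e(t)$.

If $e'(t)\ne0$, both eigenvalues increase in one of the directions tangent to the curve, and the point is regular. If $e'(t)=0$, both gradients are normal to the curve and their $y$-components have opposite signs. Since $e''(t)\ne0$, this is a simple contact of type (b). There are finitely many such points.
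\end{proof}

We now compress infinitely many periods into a bounded interval. To reach Gevrey orders close to $1$, the periodic factor of $P_0$ is first replaced by a trigonometric polynomial.

\begin{lem}\label{lem:cascade}
There is a constant $C_1$ with the following property. For every $\delta\in(0,1)$, there is a real symmetric Gevrey matrix function $S(x)$ on $[-\delta/2,\infty)$ such that:
\begin{itemize}
\item[\upshape(1)] $\|S\|\le C_1\delta$, and $S(x)=0$ for $x\ge0$;
\item[\upshape(2)] near $x=-\delta/2$, we have $S=[a,z\,|\,g,g]$ with $a'>0>z'$, $a(-\delta/2)=\delta/5$ and $z(-\delta/2)=\delta/100$;
\item[\upshape(3)] $yB+S(x)$ is tame on $[-\delta/2,0]\times\R$.
\end{itemize}
\end{lem}

\begin{proof}
The function $Q_0(t)=2^{t/4}P_0(t)$ is $4$-periodic. Let $Q$ be a $4$-periodic trigonometric polynomial with real symmetric values that is $C^3$-close to $Q_0$ and has the same $2$-jets at the times of the simple contacts. To obtain it, approximate $Q_0$ and then correct the finitely many jets by Hermite interpolation. With a Gevrey cut-off $\chi$ equal to $1$ for $t\le1$ and to $0$ for $t\ge2$, put
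$$
P(t)=2^{-t/4}\big(\chi Q_0+(1-\chi)Q\big),\qquad M(t,y)=yB+P(t).
$$

\emph{Claim: if $Q$ is close enough to $Q_0$, then $M$ is tame on $[0,8]\times\R$.}

Fix $Y$, independent of $Q$, such that $Y\ge4\|P\|$ on $[0,8]$. Since $M_0(t+4,y/2)=\frac12M_0(t,y)$, Lemma \ref{lem:loop} also holds for $4\le t\le 8$. In the region $|y|\le Y$, use Lemma \ref{lem:contact} near the simple contacts, and Lemma \ref{lem:regular} on the compact set that remains.

For $|y|\ge Y$, a unit eigenvector $u$ with eigenvalue $E$ satisfies $|E/y|\ge\frac34$ and $|\langle u,Bu\rangle-E/y|\le\frac14$. So each eigenvalue is monotone in $y$ on each of the two half-lines, with slope at least $\frac12$ in modulus. This proves the claim.

For $t\ge4$, we have $M(t+4,y/2)=\frac12M(t,y)$. Multiplying $y$ and the energy by the same factor does not change the constant of tameness. Hence $M$ is tame on all the strips $[4n,4n+4]\times\R$, $n\ge0$, with one constant.

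Choose $L$ with $1+1/L\le s$. For $-\delta/2\le x<0$, define
$$
t(x)=|x|^{-L}-t_0,\qquad t_0=(\delta/2)^{-L},\qquad S(x)=\frac\delta{100}\,P(t(x)),
$$
and let $S=0$ for $x\ge0$. Then (1) and (2) hold. On the $n$-th strip, $dx/dt\le L^{-1}(4n+t_0)^{-1-1/L}$. This is summable in $n$, which gives (3).

Finally, for small negative $x$, the entries of $S$ are finite linear combinations of functions $\exp(-\kappa|x|^{-L})$ with $\operatorname{Re}\kappa>0$. Cauchy's estimate on a disc of radius $c|x|$ bounds their $n$-th derivatives by
$$n!\,(c|x|)^{-n}e^{-c|x|^{-L}}\le C^{n+1}(n!)^{1+1/L}.$$
The left side also tends to $0$ as $x\to0$. So $S$ is Gevrey across $x=0$.
\end{proof}

\subsection{Removing the saddles}

\begin{lem}\label{lem:surgery}
Let $G(x,y)=\diag(y^2-x^2,\ -y^2-x,\ y,\ -y)$. For every $r\in(0,1)$, there is a Gevrey family $\widetilde G$ on $\R^2$ that equals $G$ outside $[-r,r]^2$ and is tame on compact sets.
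\end{lem}

\begin{proof}
\emph{Step 1: Coupling the first two entries.} For small $\rho>0$, choose Gevrey functions $\phi$ (even) and $\psi$ (odd) such that
\begin{itemize}
\item $\phi=0$ on $[0,\rho]$, $\phi'\ge0$ on $[0,\infty)$, and $\phi=y^2$ on $[2\rho,\infty)$;
\item $\psi=y$ on $[0,2\rho]$, $\psi'\ge0$ on $[0,r/2]$, $\psi=0$ on $[3r/4,\infty)$, and $|\psi\psi'|<2y^3$ on $[r/2,r]$.
\end{itemize}
The last inequality holds for small $\rho$ if $\psi$ equals $3\rho$ times a fixed cut-off on $[r/2,r]$. For $\sigma\in[0,1]$, put $\phi_\sigma=(1-\sigma)y^2+\sigma\phi$. Let $G_\sigma(y)$ have first and second blocks
$$
\begin{pmatrix}\phi_\sigma&\sigma\psi\\ \sigma\psi&-\phi_\sigma\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}0&y\\ y&0\end{pmatrix}.
$$
Then $G_1=yB$ for $|y|\le\rho$. After a constant orthogonal change of basis, $G=G_0(y)+S_0(x)$, where $S_0=[-x^2,-x\,|\,0,0]$.

If we add $\diag(a,z)$ to the first block of $G_\sigma$, its eigenvalues become
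\begin{equation}\label{eq:first}
\frac{a+z}2\pm\sqrt{\Big(\phi_\sigma+\frac{a-z}2\Big)^2+\sigma^2\psi^2}.
\end{equation}
For $y>0$, we have $\phi_\sigma'\ge0$ and $(\phi_\sigma^2+\sigma^2\psi^2)'>0$. So, for $a\ge z$ and $y\ne0$, the $y$-derivatives of \eqref{eq:first} are nonzero and have the signs of $\pm y$.

\smallskip
\emph{Step 2: The form of $\widetilde G$.} Let $\chi(y)$ be a Gevrey cut-off equal to $1$ for $|y|\le\rho/2$ and to $0$ for $|y|\ge\rho$. We take
$$
\widetilde G(x,y)=G_{\sigma(x)}(y)+S_0(x)+\chi(y)\big(\widetilde S(x)-S_0(x)\big).
$$
The functions $\sigma$ and $\widetilde S$ are chosen in Step 3. They satisfy $\sigma=0$ and $\widetilde S=S_0$ on a neighborhood of $\{|x|\ge\delta\}$, and $\|\widetilde S\|\le C\delta$ for $|x|\le\delta$, with $C$ independent of $\delta$.

Outside $(-\delta,\delta)\times(-r,r)$ we then have $\widetilde G=G$, and the entries of $G$ have no critical points there.

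Consider next the region $|x|\le\delta$, $\rho/4\le|y|\le r$. By Step 1, $G_\sigma(y)$ is invertible, and $\operatorname{sign}(Ey)\,\partial_yG_\sigma$ is positive definite on its eigenspace for $E$. This holds uniformly in $\sigma$ and $y$, by compactness. The matrices $\widetilde G$ and $\partial_y\widetilde G$ differ from $G_\sigma$ and $\partial_yG_\sigma$ by $O(\delta)$. As in the proof of Lemma \ref{lem:regular}, all points of this region are therefore regular when $\delta<r$ is small. We fix such a $\delta$.

\smallskip
\emph{Step 3: The region $|x|\le\delta$, $|y|\le\rho/4$.} Here $\widetilde G=G_{\sigma(x)}(y)+\widetilde S(x)$. On $[-\delta/2,0]$, take $\sigma=1$ and $\widetilde S=S$. This part is tame by Lemma \ref{lem:cascade}.

Elsewhere, take $\widetilde S=[a,z\,|\,g,g]$. The second block has eigenvalues $g(x)\pm y$, so it is tame for any $g$. We let $g$ be any Gevrey function of size $O(\delta)$ that matches the given germs. Choose the Gevrey functions $a,z,\sigma$ as follows.
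\begin{itemize}
\item On $[-\delta,-\delta/2]$, join the germ of $(-x^2,-x)$ at $-\delta$ to the germ in Lemma \ref{lem:cascade}(2), keeping $a'>0>z'$. This is possible since $-\delta^2<\delta/5$ and $\delta>\delta/100$. Let $\sigma=0$ near the set $\{a\le z\}$ and $\sigma=1$ near $-\delta/2$.
\item On $[0,\delta/2]$, let $\sigma=1$ and $a=z=O(\delta)$, with $a=0$ near $0$ and $a=\delta-x$ near $\delta/2$.
\item On $[\delta/2,\delta]$, let
$$(a,z)=(1-\chi_1)(\delta-x,\delta-x)+\chi_1(-x^2,-x),$$
where $\chi_1$ is nondecreasing, equal to $0$ near $\delta/2$ and to $1$ near $\delta$. Then $a\ge z$ and $a',z'<0$. Let $\sigma=1$ near the set $\{a=z\}$ and $\sigma=0$ near $\delta$.
\end{itemize}
Near each $x$ in these three intervals, the first block is in one of four situations.
\begin{itemize}
\item[(i)] $\sigma=0$ and $a',z'\neq0$. The block is $\diag(y^2+a,-y^2+z)$, and its entries have no critical points.
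\item[(ii)] $a>z$ and $a',z'\ne0$. The eigenvalues \eqref{eq:first} are simple. They have nonzero $y$-derivatives for $y\neq0$, and they equal $a$ and $z$ on $y=0$. So they have no critical points.
\item[(iii)] $\sigma=1$ and $a=z$. The eigenvalues are $a\pm y$.
\item[(iv)] $\sigma=1$ and $a',z'<0$. The $x$-derivative of the block is negative definite.
\end{itemize}
In each situation the block is tame, by Lemma \ref{lem:regular} applied to the block or to its scalar eigenvalues.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:example}]
For $j=0,1,2,3$, let
$$f_j(k)=\cos(k_1-j\pi/4)+\cos(k_2+j\pi/4).$$
Each $f_j$ is a Morse function with one minimum, one maximum and two saddles. All four functions vanish on the circle $k_1+k_2=\pi$, and their saddles are eight distinct points of this circle. At each of these points, one function has a saddle and the other three have nonzero gradients.

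Use translated coordinates $(x,y)$ at each of the eight points. By the Morse lemma and the implicit function theorem, we can compose each of the four functions with its own orientation preserving local diffeomorphism fixing the point, so that the germs become
$$y^2-x^2,\qquad-y^2-x,\qquad y,\qquad-y$$
in some order. Each such germ of a diffeomorphism extends to a diffeomorphism of $\T^2$ supported in a small disc. This gives smooth Morse functions $F_j$ with the above germs and with no other saddles.

Let $\chi$ be a Gevrey cut-off equal to $1$ near the eight points and supported where the $F_j$ are polynomials. Replace $F_j$ by $\chi F_j+(1-\chi)T_j$, where $T_j$ is a trigonometric polynomial $C^2$-close to $F_j$. The new functions are Gevrey and have the same properties.

Near each of the eight points, $\diag(F_0,\dots,F_3)$ equals $G$ up to a permutation. Replace it there by $\widetilde G$ from Lemma \ref{lem:surgery}, with $r$ small. The result is a Gevrey family $H$ on $\T^2$ that is tame near the eight squares.

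Outside the squares, $H$ is diagonal, and the only critical points of its entries are non-degenerate extrema. These are tame by the Morse lemma, since the area of $\{k:|k|^2\in I\}$ is at most $\pi|I|$. Hence $H$ is tame on $\T^2$.
\end{proof}

\section{Other Examples}

\subsection{A single band with Lipschitz gradient}

For one band, analyticity is not needed and the estimate is uniform. The proof first finds a suitable critical point by planar topology, and then turns the Lipschitz bound into a logarithm. The same two steps are used in \cite{JXY} to bound travel times in periodic flows with degenerate stagnation points.

\begin{theo}\label{theo:single}
Let $N=1$, and assume that $\nabla\lambda_1$ is Lipschitz with constant $K>0$. Then there is $E_*$ such that
$$
\mu([E_*-\eps,E_*+\eps])\ge\frac{\eps}{4\pi^2K}\log\frac K\eps\qquad\text{for }0<\eps<K.
$$
\end{theo}

\begin{proof}
View $\lambda=\lambda_1$ as a periodic function on $\R^2$. Let $U$ be the set of points $k$ whose connected component in $\{\lambda=\lambda(k)\}$ is unbounded.

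Suppose that $k_n\to k$, and that $k_n$ lies in a closed connected set whose diameter tends to $\infty$ and on which the oscillation of $\lambda$ tends to $0$. Take subcontinua joining $k_n$ to a fixed large circle, and pass to a Hausdorff limit. This shows that $k\in U$. In particular, $U$ is closed.

To see that $U\ne\emptyset$, take a Hex board of size $n$ with very small cells. Color each cell by the parity of $\lfloor n\lambda\rfloor$ at its center. By the Hex theorem \cite{Ga}, a chain of one color joins two opposite sides. Along this chain $\lfloor n\lambda\rfloor$ is the same at all centers, so the oscillation of $\lambda$ is at most $3/n$. After translating by periods, the previous paragraph applies.

Assume that $U$ contains no critical point. Then each level set of $\lambda$ meets the image of $U$ in $\T^2$ in a compact one dimensional manifold. So the level curve through any point of $U$ projects to a regular closed curve, which is non-contractible because its lift is unbounded. Nearby level curves are isotopic to it. Hence $U$ is open, and so $U=\R^2$. This is absurd, since $\lambda$ has a maximum.

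So there is a critical point $p\in U$. Put $E_*=\lambda(p)$. Every circle $|k-p|=r$ meets $\{\lambda=E_*\}$, and $|\nabla\lambda|\le Kr$ on this circle. For $\sqrt{\eps/K}\le r\le1$, the circle therefore contains an arc of length $2\eps/(Kr)$ on which $|\lambda-E_*|\le\eps$. Integrating in $r$ gives the result.
\end{proof}

\subsection{Lattice vibrations}

This is the setting of \cite{VH}. The symbol is the dynamical matrix of a harmonic crystal, and the frequencies are $\sqrt{\lambda_j(k)}$. Assume that the forces have finite range or decay exponentially, and that the crystal is stable in the sense that $\lambda_1(k)\ge c|k|^2$ on $[-\pi,\pi]^2$.

Then $\mu([-\eps,\eps])\le C\eps$, so $E_*>0$ in Theorem \ref{theo:main}. The square root is a diffeomorphism near $E_*$. Hence the frequency distribution of \emph{every} such planar crystal has an atom or an at least logarithmic peak at a positive frequency.

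\subsection{Periodic Schr\"odinger operators}

\begin{cor}
Let $V\in L^\infty(\R^2)$ be real and periodic with respect to a lattice. Every bounded connected component of the spectrum of $-\Delta+V$ has an interior point $E_*$ such that the density of states is at least $c\log(1/|E-E_*|)$ on a one-sided neighborhood of $E_*$.
\end{cor}

\begin{proof}
The Bloch operators $(-i\nabla+k)^2+V$ depend analytically on $k$ and have compact resolvents. The component consists of finitely many bands, which are separated from the others for all $k$. By \eqref{eq:reduce}, they form an analytic band system after a linear change of $k$.

The spectrum is absolutely continuous by Thomas' theorem (\cite{Th}; see \cite{Ku}), so alternative (1) of Theorem \ref{theo:main} does not occur. Filonov and Kachkovskiy \cite{FK} proved that, in two dimensions, each band attains its global maximum and minimum at only finitely many points. This excludes (2). So (3) holds, together with the pointwise bound.
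\end{proof}

\section{Conclusions}

For planar periodic operators with exponentially decaying couplings, Van Hove's conclusion holds without exceptions. Band crossings can hide individual saddles, and even all the saddles of one band. They cannot change the total count of level curves, and this count forces a logarithmic or stronger singularity. Under stretched exponential decay, infinitely many contacts may accumulate at one point, and four bands suffice to make the density of states bounded.

Two questions remain. We do not know whether two or three bands suffice in Theorem \ref{theo:example}. Also, our argument does not apply to the unbounded component of the spectrum of $-\Delta+V$. A constant potential has a bounded density of states, and it would be interesting to know whether any other periodic potential does.

\end{document}
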